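# Plasmons in the Electron Gas at Any Density and Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional quantum electron gas with its true Coulomb interaction, at any fixed density and any temperature, zero included. We prove that at long wavelengths the $f$-sum rule is exhausted at the plasma frequency $\omega_p$, as predicted by Bohm and Pines. The estimate is uniform in the volume, so the thermodynamic limit may be taken first. It implies that the dielectric function converges to $1-\omega_p^2/z^2$, in an averaged sense over small wave vectors. We also prove a central limit theorem for the longitudinal current, whose limit is the Gaussian law of a quantum oscillator of frequency $\omega_p$. Nothing is assumed about the phase of the system or the decay of its correlations.

The proof carries the transport method for classical Coulomb and Riesz gases over to quantum dynamics. The main issues are (i) estimating the commutator term without a free energy expansion, (ii) the Coulomb cusps, which prevent the use of the relevant sum rule, and (iii) obtaining local laws for states out of equilibrium.

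## 1. Introduction

The subject of this paper is the long-wavelength excitation spectrum of the homogeneous electron gas, or jellium. The system consists of $N$ electrons in a neutralizing background on the torus $\mathbb T=(\mathbb R/L\mathbb Z)^3$. Its Hamiltonian is

$$H=\frac12\sum_{i=1}^N|p_i|^2+\sum_{i<j}g(x_i-x_j)\quad\text{on }\bigwedge\nolimits^NL^2(\mathbb T;\mathbb C^2),$$

where $p_i=-\mathrm i\nabla_i$, $-\Delta g=4\pi(\delta_0-L^{-3})$ and $\int g=0$. The density and the plasma frequency are

$$\rho=N/L^3,\qquad\omega_p=\sqrt{4\pi\rho}.$$

We write $\langle\cdot\rangle$ for expectation in the Gibbs state $\Gamma=e^{-\beta H}/\operatorname{Tr}e^{-\beta H}$. For $\beta=\infty$, $\Gamma$ is the normalized projection onto the ground states.

### 1.1. Oscillator strengths

Let $(\Psi_n)$ be an orthonormal basis of eigenfunctions of $H$ and of the total momentum, with energies $E_n$ and Gibbs weights $\gamma_n$. We set

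$$\omega_{mn}=E_m-E_n,\qquad w_{mn}=(\gamma_n-\gamma_m)\,\omega_{mn}\ge0,\qquad X_{mn}=(\Psi_m,X\Psi_n),$$

$$\mathcal D(X):=\sum_{m,n}w_{mn}|X_{mn}|^2=\langle[X^*,[H,X]]\rangle.\tag{1.1}$$

Then $\mathcal D^{1/2}$ is a seminorm. For multiplication by a symmetric Lipschitz function $F$ of the positions, $\mathcal D(F)=\langle|\nabla F|^2\rangle$.

The *oscillator strength distribution* of $X$ is the probability measure

$$f_X=\frac1{\mathcal D(X)}\sum_{m,n}w_{mn}|X_{mn}|^2\,\delta_{|\omega_{mn}|}.$$

It gives the frequencies at which the gas absorbs energy from a weak probe coupled to $X$. We write $f_k$ when $X=\sum_ie^{-\mathrm ik\cdot x_i}$ with $k\in\frac{2\pi}L\mathbb Z^3\setminus\{0\}$. In that case $\mathcal D(X)=N|k|^2$, which is the $f$-sum rule, and linear response theory defines the dielectric function by

$$\frac1{\varepsilon(k,z)}=1+\omega_p^2\int\frac{f_k(d\omega)}{z^2-\omega^2},\qquad z\in\mathbb C\setminus\mathbb R.\tag{1.2}$$

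### 1.2. Goal of the paper

For free electrons, $f_k$ concentrates at frequency $0$ as $k\to0$. Bohm and Pines [BP53] predicted that the Coulomb interaction moves all of this weight to a collective mode of frequency $\omega_p$, the *plasmon*, which behaves as a quantum harmonic oscillator. Their derivation used the random phase approximation, but the conclusion is expected to be exact at every density.

The usual argument for exactness [PN66] combines sum rules with an assumption on the weight of the other excitations. Martin and Oguey [MO86] derived the long-wavelength sum rules from assumed clustering properties; see also the review [Mar88]. Morchio and Strocchi [MS86] and Broidioi and Verbeure [BV93] constructed the plasmon in infinite systems, under hypotheses on the state or on the dynamics.

Rigorous work on the random phase approximation concerns the mean-field scaling, where the coupling vanishes as $N\to\infty$ [BNPSS22, CHN23]. In that scaling, Benedikter [Ben21] and Christiansen, Hainzl and Nam [CHN22] obtained the plasmon for effective bosonic or quasi-bosonic Hamiltonians. At fixed density, the thermodynamic limit of the free energy goes back to Lieb and Narnhofer [LN75]. To our knowledge, no unconditional result on plasmons is available there, at any density.

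Our goal is to prove the prediction for $H$ itself, at all densities and temperatures.

### 1.3. Assumptions and notation

We fix a compact interval of positive densities and a number $\beta_0>0$. We take $\rho$ in that interval, $\beta\in[\beta_0,\infty]$, and $L$ larger than a constant. We also fix a real, nonzero $\varphi_0\in C_c^\infty(B(0,1))$. For $10\le R\le L/12$, we set

$$\varphi(x)=R\,\varphi_0(x/R),\qquad\psi=\nabla\varphi,\qquad V=\rho\int|\psi|^2\asymp R^3.$$

Thus $|\nabla^j\psi|\lesssim R^{-j}$. The associated linear statistic and longitudinal current are

$$A=\sum_i\varphi(x_i),\qquad J=\mathrm i[H,A]=\frac12\sum_i\big(\psi(x_i)\cdot p_i+p_i\cdot\psi(x_i)\big).$$

By translation invariance, $\mathcal D(A)=V$.

Implicit constants depend on the fixed data and on fixed exponents and radii. They never depend on $N$, $L$, $R$ or $\beta$. We write $|x|$ for the distance to $0$ on the torus, $B_r=B(0,r)$, and $\mathcal N_r(x)$ for the number of electrons in $B(x,r)$. Finally,

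$$\nu=\sum_i\delta_{x_i}-\rho\,dx,\qquad\|F\|_q=\langle|F|^q\rangle^{1/q},\qquad\|O\|_\Gamma=\langle O^*O\rangle^{1/2}.$$

### 1.4. Main results

#### 1.4.1. The plasmon and the dielectric function

**Theorem 1 (Exhaustion of the $f$-sum rule).** *We have*

$$\int(\omega-\omega_p)^2\,f_A(d\omega)\lesssim R^{-1/11}.$$

**Corollary 1.1.** *Let $2\pi/L\le\kappa\le1/20$, and let $\operatorname{Av}_\kappa$ denote the average over the wave vectors with $0<|k|\le\kappa$.*

1. *(Plane waves)* $\displaystyle\operatorname{Av}_\kappa\int(\omega-\omega_p)^2f_k(d\omega)\lesssim\kappa^{1/11}$.
2. *(Dielectric function) For each fixed $z\notin\mathbb R$,*
$$\operatorname{Av}_\kappa\Big|\frac1{\varepsilon(k,z)}-\frac1{1-\omega_p^2/z^2}\Big|^2\lesssim\kappa^{1/11}.$$
3. *(Plasma oscillations) For all $t\in\mathbb R$,*
$$\Big|\frac{\mathrm i}V\big\langle[e^{\mathrm itH}Ae^{-\mathrm itH},A]\big\rangle-\frac{\sin\omega_pt}{\omega_p}\Big|\lesssim|t|\,R^{-1/22}.$$

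The last statement shows that the response oscillates without damping over a number of periods that diverges with the wavelength.

#### 1.4.2. Fluctuations of the current

**Theorem 2 (Central limit theorem).** *For each fixed $\xi\in\mathbb R$,*

$$\Big|\big\langle e^{\mathrm i\xi J/\sqrt V}\big\rangle-\exp\Big(-\frac{\xi^2}2\cdot\frac{\omega_p}2\coth\frac{\beta\omega_p}2\Big)\Big|\lesssim R^{-1/22}.$$

The limiting variance is Planck's formula for the mean energy of an oscillator of frequency $\omega_p$. In the ground state it equals $\omega_p/2$, the zero-point energy of the plasmon.

Three limitations should be noted. The exponents are not expected to be sharp. The results concern wave packets, or equivalently averages over $k$, and they give $f_k\to\delta_{\omega_p}$ for each individual $k$ only when $|k|\ll L^{-33/34}$. Finally, $f_k$ gives no weight to zero frequency, so we do not determine the static structure factor.

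### 1.5. The transport method

The transport method was introduced by Leblé and Serfaty [LS18], developed in [Ser23], and extended to Riesz gases by Peilen and Serfaty [PS25]. One displaces the particles along a vector field chosen so that the variation of the energy reproduces a given linear statistic. The remainder is a *commutator term*, quadratic in $\nu$ (see [RS]). In [PS25] this term is controlled by applying local laws and fluctuation bounds on dyadic scales. Commutator estimates were used for quantum mean-field limits in [Ros21].

In our setting the change of variables is the unitary group $e^{-\mathrm isJ}$. Since $J$ is the time derivative of $A$, the transport identity becomes an equation of motion,

$$\ddot A+\omega_p^2A=T+\text{constant},\tag{1.3}$$

where $T$ is the sum of a kinetic term and the commutator term.

Local laws bound $T$ by $R^2$, whereas the plasmon has amplitude $R^{3/2}$. The same gap makes the classical central limit theorem in dimension three conditional [Ser23]. We close it by measuring $T$ with $\mathcal D$ rather than with the variance. Double commutators are nearly local, so $\mathcal D$ adds up over space whatever the correlations of $\Gamma$. One therefore expects $\mathcal D(T)\sim R$, while $\mathcal D(A)\sim R^3$.

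In physical terms, $\mathcal D(T)$ involves the fifth frequency moment of the dynamic structure factor. Such higher moments have been used for the classical plasma [HMP75]. For electrons, the cusps of the wave functions are expected to make this moment infinite [GL71]. We therefore cut $T$ at a small length $a$. The part at distances above $a$ is estimated with $\mathcal D$, and the part below $a$ as a quadratic form.

### 1.6. Rest of the proof and plan of the paper

The first part of the paper takes the local laws of Proposition 2.1 as given. Section 2 computes two variations of $H$ along the transport, Section 3 estimates the two parts of $T$, and Section 4 proves the main results.

The second part proves Proposition 2.1. Section 5 controls local energies in arbitrary states by removing and inserting electrons. Section 6 deduces moment bounds in equilibrium.

From now on $\beta<\infty$. The case $\beta=\infty$ follows by letting $\beta\to\infty$ at fixed $N$ and $L$, using Fatou's lemma and the convergence of $\Gamma$ in trace norm. At fixed $N$ and $L$, the eigenfunctions lie in $H^2$ with norms $O(1+|E_n|)$, which justifies the rearrangements of spectral sums below.

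## 2. Local laws and transport calculus

### 2.1. Splitting the kernel

Let $b_0$ be the normalized indicator of the centered cube of side $1/10$, convolved with a smooth radial probability density supported in $B_{1/10}$. Let $\vartheta=b_0*b_0$, and let $\eta$ be the average of $\vartheta$ over rotations. Then $\eta$ is a smooth radial probability density supported in $B_{1/2}$, and $\hat\eta\ge0$. We put $\eta_t=t^{-3}\eta(\cdot/t)$ and $g^t=g*\eta_t$.

We have $g=|x|^{-1}+O(L^{-1})$. For $t\le L$, Newton's theorem gives

$$g=g^t+g_t-ct^2L^{-3},\tag{2.1}$$

where $g_t\ge0$ is supported in $B_{t/2}$ and

$$|\nabla^jg_t|\lesssim|x|^{-1-j},\qquad|\nabla^jg^t|\lesssim(|x|+t)^{-1-j}.$$

### 2.2. Statement of the local laws

All states considered have finite energy. The excess free energy of an $N$-electron state $\sigma$ is

$$\mathcal E(\sigma)=\beta^{-1}\operatorname{Tr}\sigma(\log\sigma-\log\Gamma)\ge0.$$

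The local energy in a set $B$ is

$$\mathcal W_B=\sum_ip_i\cdot\mathbf 1_B(x_i)\,p_i+\sum_i\mathbf 1_B(x_i)\Big(1+\sum_{j\ne i}\frac{\mathbf 1_{|x_i-x_j|\le2}}{|x_i-x_j|}\Big).$$

A *bump at scale $t\ge1$* is a function $b$ supported in a ball of radius $O(t)$, with $|\nabla^jb|\lesssim t^{-j}$ for $j\le2$.

**Proposition 2.1 (Local laws).** *Fix $q,r\ge1$.*

1. *For every $N$-electron state $\sigma$ and every $x$,*
$$\operatorname{Tr}\sigma\,\mathcal W_{B(x,1)}\lesssim1+\mathcal E(\sigma).\tag{2.2}$$
2. *For every $x$ and every bump $b$ at scale $t$,*
$$\|\mathcal N_r(x)\|_q\lesssim1,\qquad\Big\|\int b\,d\nu\Big\|_q\lesssim t.\tag{2.3}$$
3. *For every Borel set $B$ and every $v\ge0$ supported in $B_r$,*
$$\sum_i\sum_{j=0}^2\|\mathbf 1_B(x_i)\nabla_i^j\|_\Gamma^2\lesssim|B|,\tag{2.4}$$
$$\Big\langle\sum_{i\ne j}\mathbf 1_B(x_i)\,\mathcal N_r(x_i)\,v(x_i-x_j)\Big\rangle\lesssim|B|\int v.\tag{2.5}$$

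We will use (2.3) with a parameter. Let $x$ range over a unit cube $Q$, and suppose that $b(x,\cdot)$ and its $x$-derivatives up to order three are bumps at scale $t$. The embedding $W^{3,1}(Q)\subset L^\infty(Q)$ gives

$$\Big\|\sup_{x\in Q}\Big|\int b(x,y)\,d\nu(y)\Big|\Big\|_q\lesssim t.\tag{2.6}$$

For instance, a dyadic partition of unity centered at $Q$ splits $\nabla g^1(x-\cdot)$ into a sum over $t=1,2,4,\dots$ of $t^{-2}$ times such bumps. Hence $h^1:=g^1*\nu$ satisfies

$$\Big\|\sup_Q|\nabla h^1|\Big\|_q\lesssim\sum_tt^{-1}\lesssim1.\tag{2.7}$$

### 2.3. The first variation

Let $\Phi_s$ be the flow of $\psi$. The unitary $e^{-\mathrm isJ}$ moves every electron by $\Phi_s$. Therefore $H(s)=e^{\mathrm isJ}He^{-\mathrm isJ}$ is a smooth family of bounded forms on $H^1$, with pair interaction $g(\Phi_sx-\Phi_sy)$. On kernels such as $g(x-y)$, the derivative along the flow is

$$D=\psi(x)\cdot\nabla_x+\psi(y)\cdot\nabla_y.$$

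We fix the cutoff length $a=R^{-3/5}$ and let $\theta$ denote convolution by $\eta_a$. We introduce the one-body operators

$$\mathsf m=p\cdot\theta\,\nabla^2\varphi\,\theta\,p,\qquad\mathsf S=\nabla^2\varphi-\theta\,\nabla^2\varphi\,\theta,$$

the function $\varphi_1=\omega_p^2(\varphi-\theta\varphi)-\frac14\Delta^2\varphi$, and the commutator term

$$\mathcal C=\frac12\iint(\psi(x)-\psi(y))\cdot\nabla g^a(x-y)\,d\nu(x)\,d\nu(y).$$

**Lemma 2.2 (Equation of motion).** *For $m\ne n$,*

$$(\omega_p^2-\omega_{mn}^2)A_{mn}=T^{\rm reg}_{mn}+T^{\rm sing}_{mn},\tag{2.8}$$

*where*

$$T^{\rm reg}=\sum_i\mathsf m_i+\sum_i\varphi_1(x_i)-\mathcal C,\qquad T^{\rm sing}=\sum_ip_i\cdot\mathsf S_i\,p_i-\sum_{i<j}Dg_a(x_i,x_j).$$

*Proof.* Since $\Psi_n\in H^2$, the curve $s\mapsto e^{-\mathrm isJ}\Psi_n$ is $C^1$ with values in $H^1$. Together with $J_{mn}=\mathrm i\omega_{mn}A_{mn}$, this gives $H'(0)_{mn}=\omega_{mn}^2A_{mn}$. Differentiating the change of variables gives

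$$-H'(0)=\sum_i\Big(p_i\cdot\nabla^2\varphi(x_i)\,p_i-\tfrac14\Delta^2\varphi(x_i)\Big)-\sum_{i<j}Dg(x_i,x_j).$$

Split $g$ by (2.1) with $t=a$. The kernel $Dg^a$ vanishes on the diagonal, and

$$\int Dg^a(x,y)\,dx=-g^a*\Delta\varphi(y)=4\pi\,\theta\varphi(y)+\text{constant}.$$

Expanding $\sum_i\delta_{x_i}=\nu+\rho\,dx$, we obtain

$$\sum_{i<j}Dg^a(x_i,x_j)=\mathcal C+\omega_p^2\sum_i\theta\varphi(x_i)+\text{constant},$$

and (2.8) follows. ∎

### 2.4. The second variation

Let $\mathcal Q=H''(0)=[J,[H,J]]$. For $s=s'=0$, the next lemma is a form of the third-moment sum rule [Puf65].

**Lemma 2.3.** *For $|s|,|s'|\le1/R$, we have* $\ \big|\langle e^{\mathrm isJ}(\mathcal Q-\omega_p^2V)e^{-\mathrm is'J}\rangle\big|\lesssim R^2$.

*Proof.* **Step 1: the transported state.** Let $\Gamma_s=e^{-\mathrm isJ}\Gamma e^{\mathrm isJ}$. The map $\Phi_s$ is uniformly bi-Lipschitz, has bounded second derivatives and is the identity outside $B_R$. Proposition 2.1 thus gives $\operatorname{Tr}\Gamma_s\mathcal W_{B_{2R}}\lesssim R^3$, and the first bound of (2.3) holds in $\Gamma_s$.

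The second bound of (2.3) also holds in $\Gamma_s$. If $t\le R$, then $b\circ\Phi_s$ is a bump at scale $t$ and $|\int(b\circ\Phi_s-b)|\lesssim|s|t^3/R\le t$. If $t>R$, then $|b\circ\Phi_s-b|\lesssim(Rt)^{-1}\mathbf 1_{B_R}$, which contributes $O(R^2/t)$. Consequently (2.6) and (2.7) hold in $\Gamma_s$.

**Step 2: local terms.** Split $g$ by (2.1) with $t=1$. The kinetic part of $\mathcal Q$ and the sum $\sum_{i<j}D^2g_1$ are bounded as forms by $CR^{-2}\mathcal W_{B_{2R}}$, because each derivative along the flow brings a factor $R^{-1}$. By Cauchy–Schwarz and Step 1, they contribute $O(R)$.

**Step 3: the long-range term.** With $G=D^2g^1$, the rest of $\mathcal Q$ is

$$\frac{\rho^2}2\iint G+\rho\iint G(x,y)\,dx\,d\nu(y)+\frac12\iint G\,d\nu\,d\nu.\tag{2.9}$$

Integration by parts gives

$$\int G(x,\cdot)\,dx=g^1*\operatorname{div}(\psi\Delta\varphi)+8\pi\,\psi\cdot(\eta*\psi).$$

The first term of (2.9) therefore equals $\omega_p^2V+O(R)$. The second equals

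$$-\rho\int\Delta\varphi\,\psi\cdot\nabla h^1+8\pi\rho\int\psi\cdot(\eta*\psi)\,d\nu,$$

which is $O(R^2)$ in $L^2(\Gamma_s)$ by (2.7) and (2.3).

For the third term, let $\chi$ be a smooth cutoff at scale $R$, equal to $1$ on $B_R$ and supported in $B_{2R}$. The kernel $G$ is symmetric and vanishes when both variables are outside $B_R$. We may thus replace it by $\chi(x)(2-\chi(y))G(x,y)$.

For $x$ in a unit cube, the dyadic piece of this kernel at distance $t$ is a bump in $y$ times $R^{-2}t^{-1}$ if $t\le R$, and times $R^{-1}t^{-2}$ if $t>R$. By (2.6), the supremum over the cube of the integral in $y$ is $O(R^{-2}\log R)$ in $L^4(\Gamma_s)$. Integrating in $x$ against $|\nu|$ over $O(R^3)$ cubes gives $O(R\log R)$ in $L^2(\Gamma_s)$. ∎

## 3. Commutator estimates

### 3.1. Control of the regular part

**Proposition 3.1.** *We have* $\mathcal D(T^{\rm reg})\lesssim Ra^{-3}$.

*Proof.* We treat the three terms of $T^{\rm reg}$ separately. Since $|\nabla\varphi_1|\lesssim R^{-2}\mathbf 1_{B_{2R}}$, the term $\sum_i\varphi_1(x_i)$ contributes $O(R^{-1})$.

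**Step 1: the commutator term.** We have

$$\mathcal D(\mathcal C)=\Big\langle\sum_i|e(x_i)|^2\Big\rangle,\qquad e(x)=\int\nabla_xDg^a(x,y)\,d\nu(y).$$

Let $x_i$ lie in a unit cube $Q$ of center $z$. If $|z|\ge2R$, the integrand is $-\nabla^2g^a(x-y)\psi(y)$, which is $|z|^{-3}$ times a bump at scale $R$. By (2.6), (2.3) and Hölder's inequality, these cubes contribute at most $C\sum_z|z|^{-6}R^2\lesssim R^{-1}$.

If $|z|<2R$, decompose dyadically in $y$ around $z$. The piece at distance of order $t\ge2$ is $R^{-1}t^{-2}$ times a bump. These pieces add up to a quantity whose supremum over $Q$ is $O(R^{-1})$ in $L^4$, so they contribute $O(R)$ in total.

On the remaining piece, contained in $\{|x-y|\le10\}$, we use

$$|\nabla_xDg^a(x,y)|\lesssim R^{-1}(|x-y|+a)^{-2},\qquad\nabla_xDg^a(x,y)\big|_{y=x}=0.$$

By Cauchy–Schwarz, the square of this piece of $e(x_i)$ is at most

$$CR^{-2}\Big(1+\mathcal N_{10}(x_i)\sum_{j\ne i}\frac{\mathbf 1_{|x_i-x_j|\le10}}{(|x_i-x_j|+a)^4}\Big).$$

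Applying (2.5), we conclude that $\mathcal D(\mathcal C)\lesssim R/a$.

**Step 2: the kinetic term at short range.** Let $M=\sum_i\mathsf m_i$. The kernel of $\mathsf m$ is supported in $\{|x-x'|\le a\}\cap B_{R+1}^2$ and is $O(R^{-1}a^{-5})$. Splitting $g$ at $t=1$, we find

$$[M,[H,M]]=\sum_i[\mathsf m_i,O_i]+\sum_i[\mathsf m_i,[U_i(x_i),\mathsf m_i]]+\sum_{i\ne j}[\mathsf m_i,[g^1(x_i-x_j),\mathsf m_j]].\tag{3.1}$$

Here $U_i=\sum_{j\ne i}g^1(\cdot-x_j)$, and

$$O_i=\tfrac12[|p_i|^2,\mathsf m_i]+\sum_{j\ne i}o_{ij},\qquad o_{ij}=[g_1(x_i-x_j),\mathsf m_i+\mathsf m_j].$$

The bound $\|\mathsf mv\|_{L^2}\lesssim R^{-1}\|v\|_{H^2(B_{2R})}$ and (2.4) give $\sum_i\|\mathsf m_i\|_\Gamma^2\lesssim R$.

The operator $[|p|^2,\mathsf m]$ has norm $O(R^{-2}a^{-3})$ and acts only in $B_{2R}$. By Hardy's inequality,

$$\|o_{ij}\|\lesssim\|\mathsf m\|_{L^2\to H^1}\lesssim R^{-1}a^{-3}.$$

Moreover, $o_{ij}$ displaces $x_i$ and $x_j$ by at most $1$, and $o_{ij}\Psi$ is supported where $|x_i-x_j|\le2$ and $|x_i|\le2R$. Hence, pointwise,

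$$\Big|\sum_{j\neq i}o_{ij}\Psi\Big|^2\le\mathcal N_2(x_i)\sum_{j\neq i}|o_{ij}\Psi|^2.$$

For $x_i$ in a unit cube $Q$ of center $z$, bound $\mathcal N_2(x_i)$ by $2$ plus the number of electrons other than $i,j$ within distance $2$ of $Q$. This weight commutes with $o_{ij}$. Therefore, by (2.3),

$$\sum_i\|O_i\|_\Gamma^2\lesssim R^{-2}a^{-6}\sum_{|z|\le3R}\langle\mathcal N_{10}(z)^3\rangle\lesssim Ra^{-6}.$$

Since $O_i^*=-O_i$, Cauchy–Schwarz bounds the expectation of the first sum in (3.1) by $CRa^{-3}$.

**Step 3: the kinetic term at long range.** The kernel of $[U_i,\mathsf m]$ is $(U_i(x)-U_i(x'))\,\mathsf m(x,x')$. We also have $\nabla U_i=\nabla h^1+O(1)$ and $\int|\mathsf m(x,x')|\,dx'\lesssim R^{-1}a^{-2}$. By Schur's test, (2.7) and (2.3), the second sum in (3.1) has expectation at most

$$CR^{-2}a^{-3}\Big\langle\sum_{x_i\in B_{2R}}\Big(1+\sup_{B(x_i,2)}|\nabla h^1|\Big)\Big\rangle\lesssim Ra^{-3}.$$

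In the third sum, the kernel is $\mathsf m(x_i,x_i')\,\mathsf m(x_j,x_j')$ times a mixed second difference of $g^1$. That difference is $O(a^2(1+|x_i-x_j|)^{-3})$. Schur's test and (2.3) now give

$$CR^{-2}a^{-2}\Big\langle\sum_{x_i,x_j\in B_{2R}}(1+|x_i-x_j|)^{-3}\Big\rangle\lesssim Ra^{-2}\log R\lesssim Ra^{-3}.\qquad∎$$

### 3.2. Control of the singular part

**Proposition 3.2.** *Let $X$ be a bounded operator with $y=\|X\|_\Gamma^2>0$, such that $\sigma=X\Gamma X^*/y$ has finite energy. Then*

$$|\langle X^*T^{\rm sing}\rangle|\lesssim R^2a\sqrt{y\,(1+\mathcal E(\sigma))}.$$

*Proof.* By (2.2) and a covering argument,

$$\langle X^*\mathcal W_{B_{2R}}X\rangle\lesssim R^3y\,(1+\mathcal E(\sigma)).$$

Write $\mathsf S=(1-\theta)\nabla^2\varphi+\theta\,\nabla^2\varphi\,(1-\theta)$. This shows that $\mathsf Sv$ is supported in $B_{2R}$, with $\|\mathsf Sv\|_{L^2}\lesssim R^{-1}a\|v\|_{H^1(B_{2R})}$. By (2.4), $\sum_i\|\mathsf S_ip_i\|_\Gamma^2\lesssim Ra^2$. Cauchy–Schwarz gives the claimed bound for the kinetic part.

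The pair part is bounded pointwise by $CR^{-1}Y$, where

$$Y=\sum_{i\ne j}\mathbf 1_{B_{2R}}(x_i)\frac{\mathbf 1_{|x_i-x_j|\le a}}{|x_i-x_j|}.$$

We have $Y\le\mathcal W_{B_{2R}}$, and $\langle Y\rangle\lesssim R^3a^2$ by (2.5). Its contribution is at most $CR^{-1}\langle X^*YX\rangle^{1/2}\langle Y\rangle^{1/2}$, which concludes the proof. ∎

## 4. Proof of Theorems 1 and 2

### 4.1. A bound in each frequency window

**Proposition 4.1.** *For every $\Omega\ge1$,*

$$\int_0^\Omega(\omega^2-\omega_p^2)^2f_A(d\omega)\lesssim\Omega^2R^{-1/5}\log R.$$

*Proof.* **Step 1: testing the equation of motion.** Let $0\le\zeta\le1$ be smooth and even, equal to $1$ on $[-\Omega,\Omega]$ and supported in $[-2\Omega,2\Omega]$, with $|\zeta'|\lesssim1$. Set

$$I=\sum_{m,n}w_{mn}\,\zeta(\omega_{mn})(\omega_p^2-\omega_{mn}^2)^2|A_{mn}|^2<\infty.$$

Define $X$ by $X_{mn}=F(\omega_{mn})A_{mn}$, where $F(\omega)=\omega\,\zeta(\omega)(\omega_p^2-\omega^2)$. Then $X^*=-X$.

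Substitute (2.8) for one factor $(\omega_p^2-\omega_{mn}^2)A_{mn}$ in $I$. In the regular part we use Cauchy–Schwarz. In the singular part we exchange $m$ and $n$ in the term carrying $\gamma_m$. This yields

$$I\le I^{1/2}\,\mathcal D(T^{\rm reg})^{1/2}+2|\langle X^*T^{\rm sing}\rangle|.\tag{4.1}$$

We also have

$$(\gamma_m+\gamma_n)\,\omega_{mn}^2=w_{mn}\,\omega_{mn}\coth(\beta\omega_{mn}/2)\le w_{mn}\,(|\omega_{mn}|+2/\beta).\tag{4.2}$$

Hence $y:=\|X\|_\Gamma^2\lesssim\Omega I$. If $y=0$, then $I=0$, so we assume $y>0$.

**Step 2: the free energy of $\sigma=X\Gamma X^*/y$.** Let $(\lambda_j,v_j)$ be the eigenvalues and eigenvectors of $\sigma$. Jensen's inequality with weights $\lambda_j|(v_j,\Psi_n)|^2$, followed by Hölder's inequality in the Schatten classes, gives

$$\beta\mathcal E(\sigma)\le\log\operatorname{Tr}(\sigma\Gamma^{-1}\sigma)\le\log\Big(y^{-2}\,\|\Gamma^{-1/2}X\Gamma^{3/4}\|_{\mathfrak S_4}^2\,\|X\Gamma^{1/4}\|_{\mathfrak S_4}^2\Big).$$

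Both $X$ and $\Gamma^{-1/2}X\Gamma^{1/2}$ have the form $\int K(t)\,e^{\mathrm itH}Ae^{-\mathrm itH}dt$. Here $K$ is, up to a constant, the Fourier transform of $F(\omega)$ or of $e^{\beta\omega/2}F(\omega)$. Bounding $\|K\|_{L^1}$ by the $H^1$ norm of these functions, we get $\|K\|_{L^1}\lesssim(1+\beta)\Omega^4e^{\beta\Omega}$. Furthermore, by Cauchy–Schwarz and (2.3),

$$\|A\Gamma^{1/4}\|_{\mathfrak S_4}^4=\operatorname{Tr}(\Gamma^{1/2}A^2)^2\le\langle A^4\rangle\lesssim R^{16}.$$

Thus $\mathcal E(\sigma)\lesssim\Omega+\log R+\log_+(1/y)$, uniformly for $\beta\ge\beta_0$. It follows that

$$y\,(1+\mathcal E(\sigma))\lesssim1+\Omega^2I\log R.$$

**Step 3: conclusion.** Inserting Propositions 3.1 and 3.2 into (4.1), we obtain

$$I\lesssim Ra^{-3}+\Omega^2R^4a^2\log R\lesssim\Omega^2R^{14/5}\log R.$$

It remains to divide by $V\asymp R^3$. ∎

### 4.2. Proof of Theorem 1

Let $\delta=R^{-1/5}\log R$ and $\Omega_0=\max(1,2\omega_p)$. Proposition 4.1 gives $\int_0^{\Omega_0}|\omega-\omega_p|\,df_A\lesssim\delta^{1/2}$. It also gives $f_A([\Omega,2\Omega])\lesssim\delta\,\Omega^{-2}$ for $\Omega\ge\Omega_0$. Summing over dyadic $\Omega$,

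$$\int|\omega-\omega_p|\,df_A\lesssim\delta^{1/2}\lesssim R^{-1/11}.$$

Expanding $(\Psi_n,(H(s)-E_n)\Psi_n)$ to second order in $s$ gives $(\Psi_n,\mathcal Q\Psi_n)=2(J\Psi_n,(H-E_n)J\Psi_n)$. Hence $\mathcal D(J)=\langle\mathcal Q\rangle$, and by Lemma 2.3,

$$\int\omega^2df_A=\frac{\mathcal D(J)}V=\omega_p^2+O(R^{-1}).$$

The theorem follows from the identity $(\omega-\omega_p)^2=(\omega^2-\omega_p^2)-2\omega_p(\omega-\omega_p)$. ∎

### 4.3. Proof of Corollary 1.1

Each $\Psi_n$ has a definite momentum. Therefore $f_A$ is the average of the measures $f_k$ with weights $|k|^2|\hat\varphi(k)|^2$, where $\hat\varphi(k)=\int\varphi\,e^{-\mathrm ik\cdot x}$. The total weight is $L^3\int|\psi|^2\lesssim L^3R^3$.

Choose $\varphi_0\ge0$ and $R=1/(2\kappa)$. The weights are then at least $cR^6$ on the shell $\kappa/2<|k|\le\kappa$. By Theorem 1, the sum of $\int(\omega-\omega_p)^2df_k$ over this shell is $O((L\kappa)^3\kappa^{1/11})$. Summing over dyadic shells proves item 1.

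Item 2 follows from (1.2), since $\omega\mapsto(z^2-\omega^2)^{-1}$ is Lipschitz on $\mathbb R$.

In item 3, the response equals $\int\omega^{-1}\sin(\omega t)\,df_A$. The integrand differs from its value at $\omega_p$ by at most $2|t||\omega-\omega_p|/\omega_p$, so Theorem 1 applies. ∎

### 4.4. Proof of Theorem 2

Let $\tau=\xi/\sqrt V$, $B=e^{\mathrm i\tau J}$ and $\Xi(\xi)=\langle B\rangle$. For $\xi$ in a bounded set, we may assume $R$ so large that $|\tau|\le1/R$. We compute in two ways the quantity

$$\mathcal D(J,B):=\sum_{m,n}w_{mn}J_{nm}B_{mn}=\langle[[J,H],B]\rangle.$$

First, Duhamel's formula and Lemma 2.3 give

$$\mathcal D(J,B)=\mathrm i\int_0^\tau\langle e^{\mathrm i(\tau-s)J}\mathcal Q\,e^{\mathrm isJ}\rangle\,ds=\mathrm i\tau\omega_p^2V\,\Xi(\xi)+O(|\tau|R^2).\tag{4.3}$$

The same lemma shows that $\mathcal D(B)=\langle H(\tau)+H(-\tau)-2H\rangle\lesssim\tau^2V\lesssim1$.

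Second, $w_{mn}=(\gamma_m+\gamma_n)\,c(|\omega_{mn}|)$, where $c(\omega)=\omega\tanh(\beta\omega/2)$. The function $c$ is $2$-Lipschitz, and $c(\omega)\ge\omega-2/\beta$. Since $J$ commutes with $B$, we have $2\langle JB\rangle=\sum(\gamma_m+\gamma_n)J_{nm}B_{mn}$. Cauchy–Schwarz then gives

$$|\mathcal D(J,B)-2c(\omega_p)\langle JB\rangle|^2\le(2+\mathcal D(B))\sum_{m,n}(\gamma_m+\gamma_n)\frac{|c(|\omega_{mn}|)-c(\omega_p)|^2}{1+c(|\omega_{mn}|)}\,\omega_{mn}^2|A_{mn}|^2.$$

By (4.2) and Theorem 1, the right-hand side is at most $CV\int(\omega-\omega_p)^2df_A\lesssim VR^{-1/11}$.

Now $\Xi'(\xi)=\mathrm i\langle JB\rangle/\sqrt V$ and $c(\omega_p)\gtrsim1$. Comparing with (4.3), we find

$$\Xi'(\xi)=-\frac{\omega_p^2}{2c(\omega_p)}\,\xi\,\Xi(\xi)+O(R^{-1/22}).$$

Integrating from $\Xi(0)=1$ proves the theorem. ∎

## 5. Local energies: removing and inserting electrons

We turn to the proof of Proposition 2.1. Let $H_n$, $Z_n$, $\Gamma_n$ and $F_n=-\beta^{-1}\log Z_n$ refer to $n$ electrons on the same torus. With $S$ the von Neumann entropy, every $n$-electron state satisfies

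$$\mathcal F(\sigma):=\operatorname{Tr}\sigma H_n-\beta^{-1}S(\sigma)\ge F_n.$$

For $n=N$, the difference is $\mathcal E(\sigma)$. We write $\langle\cdot\rangle_\sigma$ for expectation in $\sigma$. We will use that a law on $\mathbb N$ with mean $\lambda$ has Shannon entropy at most $1+\lambda$.

Let $\ell$ be a large absolute constant, chosen in the next proof, and let $0<r_0\le1$. Define the smeared potentials

$$u=\sum_jg^{r_0}(\cdot-x_j),\qquad\bar u=u*\eta_\ell=\sum_j\bar g(\cdot-x_j),\qquad\bar g=g^{r_0}*\eta_\ell.$$

In this section, constants depend on $r_0$ only where indicated.

### 5.1. The comparison state

The next lemma uses localization in Fock space (see [HLS09, Appendix A]) and Slater determinants of the type used in [GS94]. Superharmonicity plays the same role as in Thoma's work on the classical gas [Tho24].

**Lemma 5.1.** *Let $r_0\le r\le1$ and $x\in\mathbb T$. Let $\chi^2+\bar\chi^2=1$ be a smooth partition of unity with gradients $O(1/r)$, such that $\chi=1$ on $B(x,r/2)$ and $\operatorname{supp}\chi\subset B(x,r)$. Put $\chi_i=\chi(x_i)$ and*

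$$\mathcal K=\sum_ip_i\cdot\chi_i^2\,p_i+\sum_{i<j}\frac{\chi_i^2\chi_j^2}{|x_i-x_j|}.$$

*Let $\sigma$ be a state of $n\le N$ electrons. Given the positions, mark each electron independently with probability $\chi_i^2$, and let $P_j$ be the probability that $j$ electrons are marked. Then, for every integer $m\ge0$,*

$$\begin{aligned}\sum_jP_jF_{n-j+m}\le{}&\mathcal F(\sigma)-\Big\langle c\,\mathcal K+\sum_i\chi_i^2\bar u(x_i)\Big\rangle_\sigma+m\langle u(x)\rangle_\sigma\\&+C\Big(\frac{m^2}{r_0}+\frac{m^{5/3}}{r_0^2}\Big)+\frac C{r^2}\langle1+\mathcal N_1(x)\rangle_\sigma.\end{aligned}\tag{5.1}$$

*Proof.* **Step 1: removal.** The isometry $v\mapsto\chi v\oplus\bar\chi v$ maps $\sigma$ to a state on the tensor product of two Fock spaces. Let $\sigma^{\rm in}$ and $\sigma^{\rm out}$ be its marginals. Their position distributions are those of the marked and of the unmarked electrons, and $\sigma^{\rm out}=\bigoplus_jP_j\sigma_j^{\rm out}$, where $\sigma_j^{\rm out}$ has $n-j$ electrons.

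By the IMS formula, the kinetic energies satisfy

$$K(\sigma^{\rm in})+K(\sigma^{\rm out})\le K(\sigma)+Cr^{-2}\langle\mathcal N_1(x)\rangle_\sigma.$$

Also, $K(\sigma^{\rm in})\ge\frac14\langle\sum_ip_i\cdot\chi_i^2p_i\rangle_\sigma-Cr^{-2}\langle\mathcal N_1(x)\rangle_\sigma$. Subadditivity of the entropy gives

$$S(\sigma)\le S(\sigma^{\rm in})+\sum_jP_jS(\sigma_j^{\rm out})+1+\langle\mathcal N_1(x)\rangle_\sigma.$$

The Gibbs principle for free fermions in $B(x,1)$, with Dirichlet conditions, gives $\beta^{-1}S(\sigma^{\rm in})\le\frac12K(\sigma^{\rm in})+C$.

As in (2.1), we have $g\ge\bar g-C\ell^2L^{-3}$, and $\bar g\le C/\ell$. If $\mathcal S$ is the marked set, removing it lowers the interaction energy by

$$\sum_{i\in\mathcal S,\,j\notin\mathcal S}g(x_i-x_j)+\sum_{\{i,j\}\subset\mathcal S}g(x_i-x_j)\ge\sum_{i\in\mathcal S}\big(\bar u(x_i)-C\ell^2\big)-\frac C\ell|\mathcal S|^2+\sum_{\{i,j\}\subset\mathcal S}\frac1{|x_i-x_j|}.$$

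Marked electrons are within distance $2$ of each other. We fix $\ell$ so large that $C|\mathcal S|^2/\ell$ is at most $|\mathcal S|$ plus half of the last sum.

**Step 2: insertion.** The Fourier transform of $\vartheta$ vanishes on $20\pi\mathbb Z^3\setminus\{0\}$. Hence the functions $\sqrt{\vartheta(y)}\,e^{\mathrm ik\cdot y}$, $k\in20\pi\mathbb Z^3$, are orthonormal. Form the spin-up Slater determinant with the $m$ shortest vectors $k$. Rescale it by $r_0$, center it at $x$, and take the mixture over all rotations.

The resulting state has density $m\,\eta_{r_0}(\cdot-x)$, kinetic energy $O(m^{5/3}r_0^{-2})$ and interaction energy at most $Cm^2/r_0$. It is supported in $B(x,r/2)$, where $\sigma^{\rm out}$ has no electrons. Its antisymmetrized product with $\sigma_j^{\rm out}$ therefore has no exchange terms between the two factors, and has entropy at least $S(\sigma_j^{\rm out})$.

Since $g\ge-C/L$, the mean interaction between the two factors is at most

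$$m\langle u(x)\rangle_\sigma+\frac{Cm}L\,\mathbb E|\mathcal S|\le m\langle u(x)\rangle_\sigma+m^2+\frac C{L^2}\,\mathbb E|\mathcal S|^2.$$

For large $L$, the last term is absorbed as in Step 1. The $j$-th product state has free energy at least $F_{n-j+m}$. Averaging with the weights $P_j$ gives (5.1). ∎

### 5.2. Bounds on the chemical potential

Write $H_n=\frac12|p_1|^2+H_{n-1}+Y_1$, where $Y_1=\sum_{j\ge2}g(x_1-x_j)$. We define a random pair $(p,\omega)$, with expectation $\mathbf E_n$, as follows. Draw an eigenfunction of $H_n$ with its Gibbs weight, and call its energy $E$. Then measure the commuting observables $p_1$ and $H_{n-1}$, with outcomes $p$ and $E'$. Set $\omega=E-E'$.

The eigenvalue equation gives

$$\mathbf E_n\big(\omega-\tfrac12|p|^2\big)^k=\langle Y_1^k\rangle_{\Gamma_n},\qquad k=1,2.\tag{5.2}$$

The tensor product of a normalized plane wave and a normalized $(n-1)$-electron eigenfunction has antisymmetric part of squared norm at most $1/n$. Counting the two spins, for each momentum $p_0$ we get

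$$\mathbf E_n\big[e^{\beta\omega}\mathbf 1_{p=p_0}\big]\le\frac{2Z_{n-1}}{nZ_n}=\frac2n\,e^{\beta(F_n-F_{n-1})}.\tag{5.3}$$

**Lemma 5.2.** *For every $n\ge0$, we have $F_n\ge F_N-C|n-N|$.*

*Proof.* We first bound $d=\max_{0\le n<N}(F_{n+1}-F_n)$ from above. Let the maximum be attained at $n$. Then $F_{n+1-j}\ge F_n+(1-j)d$ for $0\le j\le n$.

Apply Lemma 5.1 to $\sigma=\Gamma_n$, with $m=1$ and a fixed radius $r=r_0$ such that $\rho|B_r|\le1/2$. By translation invariance, $\langle u(x)\rangle_\sigma=0$ and $\sum_jjP_j\le1/2$. Since the Fourier coefficients of $\bar g$ are nonnegative, we also have

$$\Big\langle\sum_i\chi_i^2\bar u(x_i)\Big\rangle_\sigma=L^{-3}\int\chi^2\;\Big\langle\sum_{i,j}\bar g(x_i-x_j)\Big\rangle_\sigma\ge0.$$

Thus $(1-\sum_jjP_j)\,d\le C$, and so $d\le C$.

Now let $n>N$, and let $K$ and $U$ be the kinetic and interaction energies. Sum (5.3) against $e^{-\beta|p_0|^2/4}$, using $\sum_{p_0}e^{-\beta|p_0|^2/4}\lesssim L^3$. Jensen's inequality and (5.2) give

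$$F_n-F_{n-1}\ge\mathbf E_n\big(\omega-\tfrac14|p|^2\big)-C=\frac1n\Big\langle\frac K2+2U\Big\rangle_{\Gamma_n}-C.$$

The Pauli principle gives $K\ge cn^{5/3}L^{-2}$. Formula (2.1) with $t=Ln^{-1/3}$, together with $\hat\eta\ge0$, gives $U\ge-Cn^{4/3}/L$. Hence $K/2+2U\ge-Cn$, and $F_n-F_{n-1}\ge-C$. ∎

### 5.3. Proof of the local law for arbitrary states

We write $u_\pm=\max(\pm u,0)$. The following statement contains (2.2).

**Proposition 5.3.** *For a sufficiently small fixed $r_0$, every $N$-electron state $\sigma$ satisfies*

$$\Big\langle\mathcal W_{B(x,1)}+\mathcal N_1(x)^2+\int_{B(x,1)}u_-^2+\sum_{x_i\in B(x,1)}\bar u_+(x_i)\Big\rangle_\sigma\lesssim1+\mathcal E(\sigma).\tag{5.4}$$

*Proof.* We couple estimates on the two finite quantities

$$z_*=\sup_x\langle\mathcal N_1(x)^2\rangle_\sigma,\qquad y_*=\sup_x\Big\langle\int_{B(x,1)}u_-^2\Big\rangle_\sigma.$$

Since $\bar u_-\le u_-*\eta_\ell$, we have $\langle\sup_{B(x,2)}\bar u_-^2\rangle_\sigma\lesssim y_*$.

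**Step 1: control of the energy by the potential.** Lemma 5.1 with $r=1$ and $m=0$, combined with Lemma 5.2, gives

$$\Big\langle\mathcal K+\sum_i\chi_i^2\bar u_+(x_i)\Big\rangle_\sigma\lesssim1+\mathcal E(\sigma)+\sqrt{z_*}+\sqrt{z_*y_*}.\tag{5.5}$$

We have $\mathcal N_{1/2}(x)^2\le\mathcal N_{1/2}(x)+2\mathcal K$. Covering unit balls by balls of radius $1/2$ and using Young's inequality, we obtain

$$z_*\le C\,(1+\mathcal E(\sigma)+y_*),\tag{5.6}$$

with $C$ independent of $r_0$.

**Step 2: control of the potential.** We measure $u(x)$, and then insert a number of electrons proportional to its negative part.

Take smooth real functions $(\theta_m)_{m\ge0}$ with $\sum\theta_m^2=1$ and $\sum|\theta_m'|^2\lesssim1$, such that $\operatorname{supp}\theta_0\subset(-\infty,1]$ and $\operatorname{supp}\theta_m\subset[m-1,m+1]$ for $m\ge1$. Let $\epsilon=c_0r_0$, where $c_0$ is a small constant, and define

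$$\Theta_m=\theta_m(-\epsilon u(x)),\qquad\pi_m=\langle\Theta_m^2\rangle_\sigma,\qquad\sigma_m=\Theta_m\sigma\Theta_m/\pi_m.$$

Only finitely many $\pi_m$ are nonzero. The map $\sigma\mapsto\sum\Theta_m\sigma\Theta_m$ is unital and trace preserving, so it does not decrease entropy. Consequently

$$S(\sigma)\le\sum_m\pi_mS(\sigma_m)+1+\sum_mm\pi_m.$$

Moreover,

$$\sum_j|\nabla_ju(x)|^2\le C_{r_0}\sum_j(1+|x_j-x|)^{-4},\tag{5.7}$$

and the right-hand side has expectation at most $C_{r_0}\sqrt{z_*}$. The IMS formula therefore yields

$$\sum_m\pi_m\mathcal F(\sigma_m)\le\mathcal F(\sigma)+C_{r_0}(1+\sqrt{z_*})+C\sum_mm\pi_m.$$

Apply Lemma 5.1 to $\sigma_m$, with $r=r_0$ and $m$ inserted electrons, and use Lemma 5.2. On the support of $\Theta_m$ we have $|m-\epsilon u_-(x)|\le1$ and $m\,u(x)=-m\,u_-(x)$. If $c_0$ is small enough, it follows that on this support

$$m\,u(x)+C\Big(\frac{m^2}{r_0}+\frac{m^{5/3}}{r_0^2}+m\Big)\le-\frac\epsilon2u_-(x)^2+C_{r_0}.$$

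Summing with the weights $\pi_m$, we find

$$\frac\epsilon2\langle u_-(x)^2\rangle_\sigma\le\mathcal E(\sigma)+C_{r_0}(1+\sqrt{z_*})+\Big\langle\sum_{|x_i-x|\le r_0}\bar u_-(x_i)\Big\rangle_\sigma.$$

Integrate in $x$ over a unit ball. The last term contributes at most $Cr_0^3\sqrt{z_*y_*}$. After division by $\epsilon=c_0r_0$, we get

$$y_*\le C_{r_0}\big(1+\mathcal E(\sigma)+\sqrt{z_*}\big)+Cr_0^2\,(z_*+y_*).\tag{5.8}$$

**Step 3: conclusion.** Fix $r_0$ small enough. Then (5.6) and (5.8) imply $y_*+z_*\lesssim1+\mathcal E(\sigma)$. The other terms in (5.4) are controlled by (5.5) and a covering argument, with pairs at distance at least $1/4$ bounded through $z_*$. ∎

## 6. Moment bounds in equilibrium

From now on $r_0$ is fixed, and $\chi$ is the cutoff of Lemma 5.1 with $r=1$, centered at $x$.

### 6.1. Density and potential

Let $F$ be a bounded positive symmetric Lipschitz function of the positions, with $\langle F^2\rangle=1$. The Araki–Lieb–Thirring inequality [Ara90] states that

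$$\operatorname{Tr}(F\Gamma F)^\alpha\le\operatorname{Tr}(F^{2\alpha}\Gamma^\alpha),\qquad\alpha\ge1.$$

Equality holds at $\alpha=1$. Differentiating there, and using $(F\Psi_n,(H-E_n)F\Psi_n)=\frac12\|\,|\nabla F|\Psi_n\|^2$, we obtain

$$\mathcal E(F\Gamma F)\le\beta^{-1}\langle F^2\log F^2\rangle+\tfrac12\langle|\nabla F|^2\rangle.\tag{6.1}$$

We will apply this to powers of the function

$$W(x)=1+\Big(\sum_i\chi_i^2\Big)^2+\int_{B(x,1)}u_-^2+\sum_i\chi_i^2\,\bar u_+(x_i),$$

which is bounded and Lipschitz at fixed $N$ and $L$. We also set

$$W^*(x)=\int(1+|y-x|)^{-4}W(y)\,dy.$$

By translation invariance, $\|W^*(x)\|_q\lesssim\|W(x)\|_q$. Values of $W^*$ at points a bounded distance apart are comparable.

**Lemma 6.1.** *For every fixed $q\ge1$, we have $\|W(x)\|_q+\|\bar u(x)\|_q\lesssim1$.*

*Proof.* **Step 1: deterministic bounds.** On a ball of fixed radius around $x$, the number of electrons, $\sup\bar u_-$ and $\sup|\Delta\bar u|$ are all at most $CW^*(x)^{1/2}$. So is the right-hand side of (5.7).

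Also $\bar u_+(x_i)\lesssim W^*(x_i)$, since $W\ge\bar u_+(x_i)$ on $B(x_i,1/2)$. Apply Harnack's inequality and the gradient estimate for Poisson's equation to the function $\bar u+\sup_{B(x_i,4\ell)}\bar u_-$, which is nonnegative on $B(x_i,4\ell)$. This gives

$$\sup_{B(x_i,\ell)}\big(|\bar u|+|\nabla\bar u|\big)\lesssim W^*(x_i).\tag{6.2}$$

Let $\mathcal G=\sum_j(1+|x_j-x|)^{-4}$ and $\mathcal N=\mathcal N_1(x)$. Differentiating $W(x)$ with respect to the positions, we get

$$\sum_j|\nabla_jW(x)|^2\lesssim\mathcal N^3+\mathcal G\,W^*(x)+\mathcal N\,W^*(x)^2+\mathcal N^2\mathcal G\lesssim W^*(x)^{5/2}.$$

**Step 2: moments of $W$.** Let $q\ge2$ and $F^2=W^q/\langle W^q\rangle$. Apply (5.4) to $\sigma=F\Gamma F$, and use (6.1) and $W\ge1$. By Hölder's inequality,

$$\langle W^{q+1}\rangle\lesssim\langle W^q(1+\log W)\rangle+\langle W^{q-2}(W^*)^{5/2}\rangle\lesssim\langle W^{q+1}\rangle^{\frac{q+1/2}{q+1}}.$$

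Thus all moments of $W$ and $W^*$ are bounded, and so are those of $\bar u_-$.

**Step 3: the positive part of $\bar u$.** Extend all functions periodically to $\mathbb R^3$. At distance more than $\ell$ from the electrons, the function $y\mapsto\bar u(y)-\rho|y-x|^2$ has Laplacian $(4\pi-6)\rho>0$. Its maximum is therefore attained within distance $\ell$ of an electron. By (6.2),

$$\bar u_+(x)^q\le\sum_{z\in\mathbb Z^3}\big(CW^*(x+z)-c|z|^2\big)_+^q.$$

The expectation of the summand is $O((1+|z|)^{-4})$, by the bound on $\|W^*\|_{q+2}$. This concludes the proof. ∎

*Proof of (2.3).* The bound on $\mathcal N_r$ follows from the bound on $W$. For the second bound, let $\bar\eta=\eta_{r_0}*\eta_\ell$ and write

$$\int b\,d\nu=-\frac1{4\pi}\int\bar u\,\Delta b+\int(b-\bar\eta*b)\,d\nu.$$

Both $\Delta b$ and $b-\bar\eta*b$ are $O(t^{-2})$ and are supported in a ball of radius $O(t)$. Lemma 6.1 and Minkowski's inequality give the bound $Ct$. ∎

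### 6.2. Momenta and close pairs

Let $\mathsf P=1+\langle|p_1|^4\rangle$, which is finite at fixed $N$ and $L$. We first show that, for $v\ge0$ supported in $B_r$,

$$\Big\langle\mathcal N_r(x_1)\sum_{j\ge2}v(x_1-x_j)\Big\rangle\lesssim\mathsf P^{3/4}\int v.\tag{6.3}$$

Fix an eigenfunction $\Psi$, the positions $x_2,\dots,x_N$, and a cube $Q$ of side comparable to $1$. Let $\mathcal N_Q$ be one plus the number of these positions within distance $r$ of $Q$. The Gagliardo–Nirenberg inequality in $x_1$ gives

$$\sup_Q|\Psi|^2\lesssim\|\Psi\|_{L^2(Q)}^{1/2}\|\Psi\|_{H^2(Q)}^{3/2}.$$

Therefore

$$\int_Q\mathcal N_r(x_1)\sum_{j\ge2}v(x_1-x_j)\,|\Psi|^2dx_1\lesssim\mathcal N_Q^2\,\|\Psi\|_{L^2(Q)}^{1/2}\|\Psi\|_{H^2(Q)}^{3/2}\int v.$$

Integrate in the other variables, sum over a partition into such cubes, and average with the Gibbs weights. Hölder's inequality bounds the result by

$$C\Big(\sum_Q\langle\mathcal N_Q^8\mathbf 1_Q(x_1)\rangle\Big)^{1/4}\mathsf P^{3/4}\int v.$$

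By exchangeability and (2.3), each term of the sum over $Q$ is $O(1/N)$. This proves (6.3).

Next, we have $|g-\bar g|\lesssim|x|^{-1}\mathbf 1_{|x|\le\ell}+L^{-3}$. Together with (6.2), this gives

$$Y_1^2\lesssim W^*(x_1)^2+\mathcal N_\ell(x_1)\sum_{j\ge2}\frac{\mathbf 1_{|x_1-x_j|\le\ell}}{|x_1-x_j|^2}.$$

By exchangeability and Lemma 6.1, $\langle W^*(x_1)^2\rangle\lesssim N^{-1}\int\langle W^*(x)^{5/2}\rangle\,dx\lesssim1$. Hence (6.3) yields $\langle Y_1^2\rangle\lesssim\mathsf P^{3/4}$.

Finally, consider the pair $(p,\omega)$ of Section 5.2 with $n=N$. If $\omega\le|p|^2/4$, then $|p|^4\le16(\omega-\frac12|p|^2)^2$. On the other hand, (5.3) and Lemma 5.2 show that the event $\{p=p_0,\ \omega>|p_0|^2/4\}$ has probability at most $\frac2Ne^{\beta(C_1-|p_0|^2/4)}$, for a constant $C_1$. Using (5.2), we obtain

$$\mathsf P\le C+16\langle Y_1^2\rangle+\frac2N\sum_{|p_0|^2>8C_1}|p_0|^4e^{-\beta_0|p_0|^2/8}\lesssim\mathsf P^{3/4}.$$

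Thus $\mathsf P\lesssim1$. By translation invariance, this bound is (2.4), and (6.3) becomes (2.5). The proof of Proposition 2.1 is complete. ∎
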